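\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[The $G$-closure of three conductors]{Truncated Burkholder functionals and\\ the $G$-closure of three conductors in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all effective conductivity tensors that can be obtained in $\R^2$ by mixing three isotropic conductors in prescribed proportions. In particular, we find the optimal form of the Hashin--Shtrikman bounds for three phases, which involves an elliptic integral. Every effective tensor is a limit of laminates, but when the Hashin--Shtrikman bound is not optimal, no laminate of finite rank attains the optimal one. The bounds are proved by superposing translates of the Burkholder--\v Sver\'ak function, whose quasiconvexity was established in \cite{AA}, in the manner of the truncated Burkholder functionals of \cite{MTY}.
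\end{abstract}
\maketitle

\section{Introduction}

In this paper, we solve the $G$-closure problem for three isotropic conductors in the plane, and deduce the optimal bounds for the conductivity of their isotropic mixtures.

Fix $0<\sigma_1<\sigma_2<\sigma_3<\infty$ and let $\T^2=\R^2/\mathbb Z^2$. A composite is a measurable function $\sigma\colon\T^2\to\{\sigma_1,\sigma_2,\sigma_3\}$. Its volume fractions are $\theta_l=|\{\sigma=\sigma_l\}|$, and its effective tensor is the symmetric matrix $\sigma^*$ given by
\[
\sigma^*\xi\cdot\xi=\inf_{\psi\in C^\infty(\T^2)}\int_{\T^2}\sigma\,|\xi+\nabla\psi|^2\,dx .
\]
Let $\cG$ be the closure of the set of all pairs $(\theta,\sigma^*)$. The \emph{$G$-closure problem} asks for the set
\[
G_\theta=\{\Sigma:(\theta,\Sigma)\in\cG\}.
\]
We always assume that the prescribed fractions $\theta_1,\theta_2,\theta_3$ are positive.

For two phases the problem was solved by Lurie--Cherkaev \cite{LC} and Murat--Tartar \cite{Tartar}, and the isotropic part of the answer is given by the bounds of Hashin and Shtrikman \cite{HS}. For three phases, their lower bound says that if $\lambda I\in G_\theta$, then
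\begin{equation}\label{eq:HS}
\lambda\geq\sigma_{\mathrm{HS}}:=\Bigl(\sum_{l=1}^3\frac{\theta_l}{\sigma_l+\sigma_1}\Bigr)^{-1}-\sigma_1 .
\end{equation}
This cannot be optimal in general, since it still depends on $\sigma_1$ in the limit $\theta_1\to0$. Milton \cite{Milton81} showed that it is attained when $\sigma_{\mathrm{HS}}\leq\sigma_2$. Larger ranges of attainability, also for the anisotropic version of \eqref{eq:HS}, were found by Gibiansky--Sigmund \cite{GS} and Albin--Cherkaev--Nesi \cite{ACN}; see also Liu \cite{Liu}. Nesi \cite{Nesi} improved \eqref{eq:HS} for small $\theta_1$. Cherkaev \cite{Ch} derived further isotropic bounds from pointwise conditions on the fields in optimal structures, and stated that they are attained by laminates of finite rank. Cherkaev and Zhang \cite{CZ} studied the anisotropic problem for $\sigma_3=\infty$. To our knowledge, $G_\theta$ had not been determined for three finite conductivities.

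To formulate our result, recall that $\cG$ is invariant under rotations and closed under lamination \cite{Allaire,Milton}. For diagonal tensors $\diag(\lambda_1,\lambda_2)$, lamination with normal $e_1$ takes convex combinations of $(\theta,1/\lambda_1,\lambda_2)$, and lamination with normal $e_2$ takes convex combinations of $(\theta,\lambda_1,1/\lambda_2)$. Let $\cL$ be the smallest closed set of triples $(\theta,\lambda_1,\lambda_2)$ that contains the three pure phases and is stable under these two operations, and let $\cL_\theta$ be its slice at $\theta$. For $\gamma\in\R^3$ and $A\in\R^{2\times2}$, put
\[
W_l(A)=\tfrac12\sigma_l|A|^2+\gamma_l,\qquad W=\min\{W_1,W_2,W_3\},
\]
where $|A|$ is the Frobenius norm, and define
\begin{align*}
Q_\gamma(a,b)&=\min_{(\theta,\Sigma)\in\cG}\bigl(\tfrac12\Sigma_{11}a^2+\tfrac12\Sigma_{22}b^2+\gamma\cdot\theta\bigr),\\
R_\gamma(a,b)&=\min_{(\theta,\lambda_1,\lambda_2)\in\cL}\bigl(\tfrac12\lambda_1a^2+\tfrac12\lambda_2b^2+\gamma\cdot\theta\bigr).
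\end{align*}
As in the work of Kohn and Strang \cite{KS}, $Q_\gamma(a,b)$ is the value at $\diag(a,b)$ of the quasiconvex envelope of $W$. We compute it in Proposition~\ref{prop:envelope} below. Let $\widetilde Q_\gamma$ denote the same function for the conductivities $1/\sigma_3<1/\sigma_2<1/\sigma_1$, and let $\tilde\theta=(\theta_3,\theta_2,\theta_1)$.

\begin{theorem}[The $G$-closure of three phases]\label{thm:G}
Let $\Sigma$ be a symmetric matrix with eigenvalues $0<\lambda_1\leq\lambda_2$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Sigma\in G_\theta$.
\item[(ii)] $(\lambda_1,\lambda_2)\in\cL_\theta$.
\item[(iii)] For all $\gamma_1>\gamma_2>\gamma_3$ and all $a\geq b\geq0$,
\[
\frac{\lambda_1a^2+\lambda_2b^2}{2}+\gamma\cdot\theta\geq Q_\gamma(a,b),
\qquad
\frac{a^2}{2\lambda_2}+\frac{b^2}{2\lambda_1}+\gamma\cdot\tilde\theta\geq\widetilde Q_\gamma(a,b).
\]
\end{enumerate}
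\end{theorem}

For isotropic tensors the answer is a single formula. For $\sigma_1\leq t\leq\sigma_2$, set
\begin{equation}\label{eq:K}
\Phi(u,t)=\int_u^t\frac{(\sigma_3-\sigma_2)\,dv}{\sqrt{(\sigma_2^2-v^2)(\sigma_3^2-v^2)}},
\qquad
K(t)=\inf_{0\leq u<\sigma_1}\frac{\sigma_1-u\cos\Phi(u,t)}{\sigma_1^2-u^2},
\end{equation}
and define $H(t)$ by
\begin{equation}\label{eq:H}
\frac1{H(t)+t}=\frac{\theta_1+\theta_2}{\sigma_2+t}+\frac{\theta_3}{\sigma_3+t}
+\theta_1\frac{(\sigma_2-\sigma_1)\bigl(1+(\sigma_3-\sigma_1)K(t)\bigr)}{(\sigma_2+t)(\sigma_3+t)} .
\end{equation}
We will see that $H$ is continuous and that $H(\sigma_1)=\sigma_{\mathrm{HS}}$.

\begin{theorem}[Optimal isotropic bounds]\label{thm:iso}
We have $\lambda I\in G_\theta$ if and only if $\sigma_{\min}\leq\lambda\leq\sigma_{\max}$, where
\[
\sigma_{\min}=
\begin{cases}
\sigma_{\mathrm{HS}},&\sigma_{\mathrm{HS}}\leq\sigma_2,\\[1mm]
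\displaystyle\max_{\sigma_1\leq t\leq\sigma_2}H(t),&\sigma_{\mathrm{HS}}>\sigma_2,
\end{cases}
\]
and $1/\sigma_{\max}$ is given by the same formula for the conductivities $1/\sigma_3<1/\sigma_2<1/\sigma_1$ and the fractions $\tilde\theta$.
\end{theorem}

As $\theta_1\to0$ with $\theta_2/\theta_3$ fixed, $H$ converges to a strictly increasing function that exceeds $\sigma_2$. Hence $\sigma_{\min}>\sigma_{\mathrm{HS}}$ for small $\theta_1$. Whenever this happens, infinitely many laminations are needed.

\begin{theorem}[Finite rank is not enough]\label{thm:rank}
If $\sigma_{\min}>\sigma_{\mathrm{HS}}$, then every laminate of finite rank with volume fractions $\theta$ satisfies $\frac12\tr\sigma^*>\sigma_{\min}$.
\end{theorem}

In particular, for finite $\sigma_3$ the finite rank structures of \cite{Ch} are not optimal in this range. We do not treat four or more phases, or higher dimensions.

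The classical bounds come from the translation method, which compares $W$ with a null Lagrangian containing the term $-t\det A$. The worst conductor forces $t\leq\sigma_1$, and this is the source of the loss in \eqref{eq:HS}. We get past this restriction with the following theorem. Write a real $2\times2$ matrix as $A\zeta=z\zeta+w\bar\zeta$, with $z,w\in\mathbb C$, and call a continuous function $F$ \emph{quasiconvex} if $\int_{\T^2}F(A+D\psi)\,dx\geq F(A)$ for all $A$ and all $\psi\in C^\infty(\T^2;\R^2)$.

\begin{theorem}[{\cite[Theorem~1]{AA}; see also \cite[Section~6]{MTY}}]\label{thm:L}
For every $r>0$, the function
\[
L_r(A)=
\begin{cases}
|z|^2-|w|^2,&|z|+|w|\leq r,\\
2r|z|-r^2,&|z|+|w|>r,
\end{cases}
\]
is quasiconvex.
\end{theorem}

This function is due to Burkholder and \v Sver\'ak. Neelakantan Memana, Trudinger and Yung \cite{MTY}, following Baernstein and Montgomery-Smith \cite{BMS}, integrate $\det-L_r$ in $r$ up to a cutoff. They use the resulting truncated Burkholder functionals to prove the local Burkholder inequality, and from it an endpoint Pucci maximum principle. We use the same kind of superposition, but we let the center of $L_r$ move together with its radius. The result is a quasiconvex function in which the coefficient $t$ depends on the matrix: it may exceed $\sigma_1$ near the mean field, while it stays below $\sigma_1$ at the fields carried by the worst conductor. Requiring this function to touch two of the wells $W_l$ for every $t$ gives a differential equation, which is solved by the integral in \eqref{eq:K}. The same equation describes the optimal laminates. In this way we obtain the following result, from which Theorems~\ref{thm:G} and~\ref{thm:iso} are deduced.

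\begin{proposition}[The three-well envelope]\label{prop:envelope}
Let $\gamma_1>\gamma_2>\gamma_3$ and $\cK=\{(a,b):a\geq b\geq0\}$. Then $Q_\gamma=R_\gamma$ on $\cK$. This function equals $\Pi$ on the cell of each translation $\Pi$ listed in Section~\ref{sec:list}, and it equals $W$ at all other points of $\cK$.
\end{proposition}

The article is organized as follows. Section~\ref{sec:translations} introduces the translations, their cells and the differential equation. Section~\ref{sec:lower} derives two lower bounds for $Q_\gamma$ from Theorem~\ref{thm:L}, and Section~\ref{sec:envelope} proves Proposition~\ref{prop:envelope}. Theorems~\ref{thm:G}, \ref{thm:iso} and~\ref{thm:rank} are proved in Sections~\ref{sec:G}, \ref{sec:iso} and~\ref{sec:rank}. Besides Theorem~\ref{thm:L}, we use only classical facts about composites, for which we refer to \cite{Allaire,Milton}.

\section{Translations touching two wells}\label{sec:translations}

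In Sections~\ref{sec:translations}--\ref{sec:envelope} we fix $\gamma_1>\gamma_2>\gamma_3$ and write $Q$, $R$ for $Q_\gamma$, $R_\gamma$. We have $\frac12|A|^2=|z|^2+|w|^2$ and $\det A=|z|^2-|w|^2$. We identify a point $(a,b)$ with $\diag(a,b)$, for which $z=(a+b)/2$ and $w=(a-b)/2$.

\subsection{Translations}

A \emph{translation} is a function
\[
\Pi(A)=2p\Re z+2q\Re w-t\det A+e,\qquad p>0,\quad q\geq0,\quad t\geq0,\quad e\in\R .
\]
It is a null Lagrangian, and it is affine on horizontal and vertical lines of the $(a,b)$-plane. If $t<\sigma_l$, then
\begin{equation}\label{eq:square}
W_l-\Pi=(\sigma_l+t)\Bigl|z-\frac p{\sigma_l+t}\Bigr|^2+(\sigma_l-t)\Bigl|w-\frac q{\sigma_l-t}\Bigr|^2+m_l,
\end{equation}
where
\[
m_l=\gamma_l-e-\frac{p^2}{\sigma_l+t}-\frac{q^2}{\sigma_l-t}.
\]
The minimum $m_l$ is attained at $X_l=(a_l,b_l)$, where
\begin{equation}\label{eq:X}
a_l=\frac p{\sigma_l+t}+\frac q{\sigma_l-t},\qquad b_l=\frac p{\sigma_l+t}-\frac q{\sigma_l-t}.
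\end{equation}
Put $\beta_l=(\sigma_l-t)/(\sigma_l+t)$. For $i<j$ and $t<\sigma_i$, it follows from \eqref{eq:X} that
\begin{equation}\label{eq:order}
a_i>a_j,\qquad \operatorname{sign}(b_i-b_j)=\operatorname{sign}(\beta_i\beta_j-q/p).
\end{equation}

For $i<j$, we call $\Pi$ an \emph{$(i,j)$-translation} if $t<\sigma_i$ and $m_i=m_j=0$. Set
\[
P_\pm=(\sigma_i\pm t)(\sigma_j\pm t),\qquad \rho=\Bigl(\frac{\gamma_i-\gamma_j}{\sigma_j-\sigma_i}\Bigr)^{1/2}.
\]
The equation $m_i=m_j$ reads $p^2/P_++q^2/P_-=\rho^2$. Thus the $(i,j)$-translations are parametrized by $t\in[0,\sigma_i)$ and $\varphi\in[0,\pi/2)$, through
\begin{equation}\label{eq:param}
p=\rho\sqrt{P_+}\cos\varphi,\qquad q=\rho\sqrt{P_-}\sin\varphi ,
\end{equation}
and $e$ is determined by $m_j=0$. If $l$ is the remaining index and $t<\sigma_l$, substitution gives
\begin{equation}\label{eq:third}
m_l=\gamma_l-\gamma_i-(\sigma_i-\sigma_l)\rho^2\bigl(1+(\sigma_j-\sigma_l)h_l\bigr),
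\qquad h_l=\frac{\sigma_l-t\cos2\varphi}{\sigma_l^2-t^2}.
\end{equation}
In particular,
\begin{equation}\label{eq:monotone}
\text{for $l=1$ and for $l=3$, $m_l$ is nonincreasing in $\varphi$ at fixed $t$.}
\end{equation}

\subsection{Simple translations}\label{sec:simple}

An $(i,j)$-translation is \emph{simple} if $b_i=b_j$. By \eqref{eq:order} this means $\varphi=\varphi_{ij}(t):=\arctan\sqrt{P_-/P_+}$, while $b_i>b_j$ if and only if $\varphi<\varphi_{ij}$. The function $\varphi_{ij}$ decreases from $\pi/4$ at $t=0$ to $0$ at $t=\sigma_i$. More precisely, with a dot denoting $d/dt$,
\begin{equation}\label{eq:steep}
\cos2\varphi_{ij}=\frac{(\sigma_i+\sigma_j)t}{\sigma_i\sigma_j+t^2},\qquad
\dot\varphi_{ij}=-\frac{\sigma_i\sigma_j-t^2}{\sigma_i\sigma_j+t^2}\,\frac{\sigma_i+\sigma_j}{2\sqrt{P_+P_-}}
<-\frac{\sigma_j-\sigma_i}{2\sqrt{P_+P_-}} .
\end{equation}
For a simple translation,
\[
X_i=\omega\,(\sigma_j,t),\qquad X_j=\omega\,(\sigma_i,t),\qquad \omega=\rho\sqrt{2/(\sigma_i\sigma_j+t^2)} .
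\]
Its \emph{cell} is the horizontal segment $[X_j,X_i]$. At $t=0$ this lies on the axis $b=0$.

As $t\uparrow\sigma_i$, the simple translations and the points $X_i$, $X_j$ converge. We call the limit the \emph{terminal $(i,j)$-translation}. It has $q=0$, its point $X_j$ lies on the diagonal $a=b$, and it equals $W_i$ on the whole line $a+b=a_i+b_i$. Its cell is the triangle
\begin{equation}\label{eq:triangle}
\{(a,b): b_j\leq b\leq a,\ a+b\leq a_i+b_i\}.
\end{equation}

\begin{lemma}\label{lem:m3}
Along the simple $(1,2)$-translations, $m_3$ is increasing in $t\in[0,\sigma_1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:third} it suffices to show that $h_3$ decreases. By \eqref{eq:steep},
\[
(\sigma_3^2+\sigma_1\sigma_2)h_3=\frac{\sigma_3(\sigma_3-\sigma_1)(\sigma_3-\sigma_2)}{\sigma_3^2-t^2}+\frac{\sigma_1\sigma_2(\sigma_1+\sigma_2)}{\sigma_1\sigma_2+t^2}.
\]
Differentiate with respect to $t^2\leq\sigma_1^2$. The first term contributes at most $\sigma_3/(\sigma_1+\sigma_3)^2\leq1/(4\sigma_1)$. The second contributes at most $-\sigma_2/(\sigma_1(\sigma_1+\sigma_2))\leq-1/(2\sigma_1)$.
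\end{proof}

\subsection{The differential equation}\label{sec:flow}

Let $n=1$ or $n=3$. An \emph{$n$-trajectory} is a family $\Pi_t$ of $(i,j)$-translations, where $\{i,j\}=\{2,n\}$, such that
\begin{equation}\label{eq:flow}
\dot\varphi=\frac{\sigma_2-\sigma_n}{2\sqrt{P_+P_-}} .
\end{equation}
The angles of two $n$-trajectories differ by a constant. To each translation of an $n$-trajectory we attach
\[
Z=(c,s):=(a_2,b_n),\qquad \kappa=\frac{c+s}2,\qquad r=\frac{c-s}2 .
\]
Its \emph{cell} is the union of the horizontal segment $[X_n,Z]$ and the vertical segment $[Z,X_2]$.

\begin{lemma}\label{lem:flow}
Along an $n$-trajectory,
\begin{gather}
\dot p=\kappa,\qquad \dot q=-r,\qquad \dot\Pi_t(A)=-\det(A-Z),\label{eq:dotPi}\\
\dot c=-\frac{\sigma_2(b_2-b_n)}{\sigma_2^2-t^2},\qquad \dot s=\frac{\sigma_n(a_2-a_n)}{\sigma_n^2-t^2},\label{eq:dotZ}
\end{gather}
and $\dot m_l=(a_l-c)(b_l-s)$ whenever $t<\sigma_l$.
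\end{lemma}

\begin{proof}
By \eqref{eq:X},
\[
2\kappa=p\frac{\dot P_+}{P_+}+q\frac{\sigma_n-\sigma_2}{P_-},\qquad
2r=p\frac{\sigma_n-\sigma_2}{P_+}-q\frac{\dot P_-}{P_-}.
\]
Differentiating \eqref{eq:param} and using \eqref{eq:flow}, we get $\dot p=\kappa$ and $\dot q=-r$. Since
\[
\det(A-Z)=|z-\kappa|^2-|w-r|^2=\det A-2\kappa\Re z+2r\Re w+cs,
\]
the function $\dot\Pi_t(A)+\det(A-Z)$ does not depend on $A$. As $X_l$ minimizes $W_l-\Pi_t$, we have $\dot m_l=-\dot\Pi_t(X_l)$. For $l=2$, both $\dot m_2$ and $\det(X_2-Z)$ vanish. This proves \eqref{eq:dotPi} and the formula for $\dot m_l$.

Finally, differentiating $\sigma_la_l+tb_l=p+q$ and $ta_l+\sigma_lb_l=p-q$ gives
\[
\sigma_l\dot a_l+t\dot b_l=s-b_l,\qquad t\dot a_l+\sigma_l\dot b_l=c-a_l .
\]
Solving with $l=2$ and with $l=n$ gives \eqref{eq:dotZ}.
\end{proof}

Consider a $3$-trajectory with $0<\varphi<\varphi_{23}$ on $[u,T)$, where $T\leq\sigma_2$. Then $b_2>b_3$, so $\dot c<0<\dot s$ and $s<c$. Hence $Z$, $\Pi_t$, $X_3$ and $X_2$ have limits as $t\uparrow T$; for $X_2$, note that $b_2=2p/(\sigma_2+t)-c$. We denote the limit of $\Pi_t$ by $\Pi_T$, and put
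\[
\Delta_T=\{(a,b):s(T)\leq b\leq a\leq c(T)\}.
\]
If $T=\sigma_2$, then $\varphi\to0$, and $b_2-b_3\to0$ because $\dot c$ is integrable. So in this case $\Pi_T$ is the terminal $(2,3)$-translation, with the same points $X_2,X_3$, and $\Delta_T$ contains its cell.

\subsection{The list of cells}\label{sec:list}

At $t=0$ we have $m_l=\gamma_l-e-(p^2+q^2)/\sigma_l$. Thus, for an $(i,j)$-translation with $t=0$, the number $m_l$ is the height of the point $(1/\sigma_l,\gamma_l)$ above the line through $(1/\sigma_i,\gamma_i)$ and $(1/\sigma_j,\gamma_j)$. We distinguish three cases, according to the sign of $m_2$ along the simple $(1,3)$-translations.

\medskip
\emph{Case A: $m_2\leq0$ at $t=0$.} The list consists of all simple and terminal $(2,3)$- and $(1,2)$-translations. Here we put $t_0=0$. By the preceding remark, at $t=t_0$ every $(2,3)$-translation has $m_1\geq0$, and every $(1,2)$-translation has $m_3\geq0$.

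\medskip
\emph{Case B: $m_2>0$ for all $t\in[0,\sigma_1)$.} The list consists of all simple and terminal $(1,3)$-translations.

\medskip
\emph{Case C: $m_2>0$ at $t=0$, and $m_2$ has a first zero $t_0\in(0,\sigma_1)$.} The list begins with the simple $(1,3)$-translations with $t\leq t_0$. We call the last of these the \emph{seed}. It has $m_1=m_2=m_3=0$ and $q/p=\beta_1\beta_3$. Since $\beta_1<\beta_2<\beta_3$, \eqref{eq:order} shows that the seed satisfies
\[
b_2>b_1=b_3>0 .
\]
Two trajectories start from the seed, with the same point $Z$, and we add both of them to the list.

The \emph{left branch} is the $3$-trajectory, followed for increasing $t$ as long as $0<\varphi<\varphi_{23}$. Let $T_3\leq\sigma_2$ be its final time.
\begin{itemize}
\item If $T_3<\sigma_2$ and $\varphi(T_3)=0$, then $q=0$, $X_3=(s,s)$ and $X_2=(c,c)$ at $T_3$. We then call $\Pi_{T_3}$ terminal, and give it the cell $\Delta_{T_3}$.
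\item Otherwise $\varphi(T_3)=\varphi_{23}(T_3)$. We then add the simple $(2,3)$-translations with $t\geq T_3$ and the terminal one.
\end{itemize}

The \emph{right branch} is the $1$-trajectory, followed for decreasing $t$ as long as $\varphi>\varphi_{12}$, that is, as long as $b_2>b_1$. By \eqref{eq:dotZ}, both $c$ and $s$ increase as $t$ decreases. At $t=0$, the inequality $b_1>0$ would give $b_1=\sigma_2b_2/\sigma_1>b_2$. So this branch ends at a time $T_1>0$, at a simple $(1,2)$-translation. We add the simple $(1,2)$-translations with $t\geq T_1$ and the terminal one.

\medskip
All the listed cells lie in $\cK$, because $q\geq0$, and because $s>0$ and $b_2\geq s$ along both branches.

\section{Lower bounds from Theorem~\ref{thm:L}}\label{sec:lower}

For any composite, and with $\gamma(x)=\gamma_l$ on $\{\sigma=\sigma_l\}$,
\[
\tfrac12\tr(A\sigma^*A^{\mathsf T})+\gamma\cdot\theta=\inf_\psi\int_{\T^2}\bigl(\tfrac12\sigma|A+D\psi|^2+\gamma(x)\bigr)dx\geq\inf_\psi\int_{\T^2}W(A+D\psi)\,dx .
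\]
Consequently,
\begin{equation}\label{eq:minorant}
B\text{ quasiconvex and }B\leq W\quad\Longrightarrow\quad B(a,b)\leq Q(a,b).
\end{equation}
The translation method is the case $B=\Pi$. We will build better minorants from two families of functions. For $\kappa\in\R$ and $r\in\R$, put
\begin{align*}
U_{\kappa,r}(A)&=\bigl(r-|w|-|z-\kappa|\bigr)_+\bigl(r-|w|+|z-\kappa|\bigr),\\
V_{\kappa,r}(A)&=\bigl(\Re z-\kappa-|w-r|\bigr)_+\bigl(\Re z-\kappa+|w-r|\bigr).
\end{align*}
On symmetric matrices, $V_{\kappa,r}$ is a translate of one of the functions of \v Sver\'ak \cite{Sverak}. Up to null Lagrangians, both functions in the next lemma belong to the family of separating functions of Sz\'ekelyhidi and Faraco \cite{FS}; see \cite{Guerra}.

\begin{lemma}\label{lem:UV}
The function $U_{\kappa,r}+2r|w|$ is quasiconvex for $r>0$, and $V_{\kappa,r}+(\Im z)^2$ is quasiconvex for every $r$.
\end{lemma}

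\begin{proof}
We have
\begin{equation}\label{eq:Lr}
L_r(A)+r^2=\bigl(r-|z|-|w|\bigr)_+\bigl(r-|z|+|w|\bigr)+2r|z| .
\end{equation}
Quasiconvexity is preserved by the reflection $\zeta\mapsto\bar\zeta$ of the domain, which interchanges $z$ and $w$, and by adding a constant matrix to the argument. This gives the first assertion.

For the second, write \eqref{eq:Lr} with radius $N$ at the point $(z',w-r)$, where $z'=z-\kappa-N$, and add the affine function $2N\Re z'$. As $N\to\infty$,
\[
N-|z'|\to\Re z-\kappa,\qquad 2N\bigl(|z'|+\Re z'\bigr)\to(\Im z)^2,
\]
locally uniformly. Quasiconvexity passes to the limit.
\end{proof}

\begin{proposition}[Lower bound along a $3$-trajectory]\label{prop:left}
Let $0\leq u<\sigma_1$ and $u<T\leq\sigma_2$. Consider a $3$-trajectory with $0<\varphi<\varphi_{23}$ on $[u,T)$ and $m_1(u)\geq0$. Then $Q\geq\Pi_T$ on $\Delta_T$.
\end{proposition}

\begin{proof}
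\emph{Step 1: reduction to $b_1(u)\leq b_3(u)$.}
As long as $t<\sigma_1$ and $b_1>b_3$, Lemma~\ref{lem:flow} gives $\dot m_1=(a_1-a_2)(b_1-b_3)>0$. If $b_1\leq b_3$ at some time in $[u,\min\{T,\sigma_1\})$, we replace $u$ by the first such time, and still have $m_1(u)\geq0$. Suppose there is no such time. Then $T\leq\sigma_1$, since otherwise $q(\sigma_1)>0$ and $b_1\to-\infty$ as $t\uparrow\sigma_1$. Moreover $m_1\geq0$ on $[u,T)$. Hence $\Pi_T\leq W$, and \eqref{eq:minorant} applies directly.

\medskip
\emph{Step 2: the minorant.}
For $A=(z,w)$, write $\hat A=(z,|w|)$, and define
\begin{equation}\label{eq:B}
B(A)=\Pi_u(\hat A)+\int_u^TU_{\kappa(t),r(t)}(A)\,dt .
\end{equation}
By \eqref{eq:dotPi}, $q(u)=q(T)+\int_u^Tr\,dt$. Therefore
\begin{equation}\label{eq:Bsplit}
B(A)=2p(u)\Re z-u\det A+e(u)+2q(T)|w|+\int_u^T\bigl(U_{\kappa,r}(A)+2r|w|\bigr)dt .
\end{equation}
Since $q(T)\geq0$, Lemma~\ref{lem:UV} shows that $B$ is quasiconvex.

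Let $D_t=\{|z-\kappa(t)|+|w|\leq r(t)\}$. Since $\dot r+|\dot\kappa|=\max\{\dot c,-\dot s\}<0$, the quantity $r(t)-|z-\kappa(t)|$ is strictly decreasing in $t$ for each $z$. In particular the sets $D_t$ decrease. The function $U_{\kappa,r}$ vanishes outside $D_t$, and on $D_t$ it equals $-\det(\hat A-Z)=\dot\Pi_t(\hat A)$. Hence
\begin{equation}\label{eq:stopped}
B(A)=\Pi_{t(A)}(\hat A),
\end{equation}
where $t(A)$ is the last time at which $A\in D_t$, and $t(A)=u$ if $A\notin D_u$. Since $\Delta_T\subset D_T$, we have $B=\Pi_T$ on $\Delta_T$. It remains to show that $B\leq W$.

\medskip
\emph{Step 3: comparison with the wells.}
Every $\Pi_t$ lies below $W_2$ and $W_3$, and $W_l(\hat A)=W_l(A)$. So \eqref{eq:stopped} gives $B\leq W_2$ and $B\leq W_3$. Since $m_1(u)\geq0$, it also gives $B\leq W_1$ outside the interior of $D_u$.

To treat the interior of $D_u$, we first show that
\begin{equation}\label{eq:key}
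(\sigma_1-t)y<q(t)\qquad\text{for }u<t<T,\quad 0\leq y\leq r(t).
\end{equation}
This is clear for $t\geq\sigma_1$. At $t=u$ we have $q/(\sigma_1-u)=(a_1-b_1)/2\geq(a_2-b_3)/2=r$, by Step~1. For $t<\sigma_1$,
\begin{equation}\label{eq:gap}
\frac d{dt}\bigl(q-(\sigma_1-t)r\bigr)=-(\sigma_1-t)\dot r>0 .
\end{equation}
This proves \eqref{eq:key}. Now fix $z$ and vary $y=|w|$. In the interior of $D_u$, differentiating \eqref{eq:B} gives, with $t=t(A)$,
\[
\partial_y(W_1-B)=2(\sigma_1-u)y-2q(u)+2\int_u^{t}(r(v)-y)\,dv=2\bigl((\sigma_1-t)y-q(t)\bigr).
\]
By \eqref{eq:key}, this is negative when $u<t(A)<T$ and nonpositive when $t(A)=T$. We increase $y$ until we reach $\partial D_u$, where $W_1-B\geq0$, and conclude that
\begin{equation}\label{eq:strict}
W_1>B\quad\text{on }D_t\quad\text{for every }t\in(u,T).
\end{equation}
These sets exhaust the interior of $D_u$. Thus $B\leq W$, and \eqref{eq:minorant} completes the proof.
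\end{proof}

\begin{proposition}[Lower bound along a $1$-trajectory]\label{prop:right}
Let $0\leq T\leq u<\sigma_1$. Consider a $1$-trajectory with $\varphi\geq\varphi_{12}$ on $[T,u]$, such that $m_3(u)\geq0$ and $b_1(u)\geq b_3(u)$. Then $Q\geq\Pi_T$ on $\{a\geq c(T),\ b\geq s(T)\}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:UV}, the function
\[
B(A)=\Pi_u(A)+\int_T^u\bigl(V_{\kappa(t),r(t)}(A)+(\Im z)^2\bigr)dt
\]
is quasiconvex. It depends on $\Im z$ only through the term $-T(\Im z)^2\leq0$. So it suffices to verify $B\leq W$ when $z=x$ is real, that is, for symmetric $A$.

For such $A$, the function $V_{\kappa,r}$ equals $\det(A-Z)=-\dot\Pi_t(A)$ if $A\geq Z(t)$ as a quadratic form, and it vanishes otherwise. By \eqref{eq:dotZ}, $\dot c\leq0$ and $\dot s<0$. Hence $B(A)=\Pi_{t(A)}(A)$, where $t(A)$ is the smallest $t\in[T,u]$ with $A\geq Z(t)$, and $t(A)=u$ if there is none. It follows that $B=\Pi_T$ on the stated quadrant, that $B\leq W_1$ and $B\leq W_2$, and that $B\leq W_3$ outside the open cone $\{A>Z(u)\}$.

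Inside this cone we have, with $t=t(A)$, both $x\geq\kappa(t)$ and
\[
\partial_x(W_3-B)=2\bigl((\sigma_3+t)x-p(t)\bigr)\geq2\bigl((\sigma_3+t)\kappa(t)-p(t)\bigr).
\]
The expression $(\sigma_3+t)\kappa-p$ has derivative $(\sigma_3+t)\dot\kappa\leq0$. At $t=u$ it equals $\frac12(\sigma_3+u)(a_2+b_1-a_3-b_3)\geq0$. So it is nonnegative on $[T,u]$. Decreasing $x$ until $A$ leaves the cone, we obtain $B\leq W_3$ there too. We conclude by \eqref{eq:minorant}.
\end{proof}

\section{Proof of Proposition~\ref{prop:envelope}}\label{sec:envelope}

Clearly $Q\leq R\leq W$, and both $Q$ and $R$ are symmetric in $a$ and $b$. Moreover, $R$ is convex in each variable separately. Indeed, if $a=\mu a'+(1-\mu)a''$ and $1/\lambda_1=\mu/\lambda_1'+(1-\mu)/\lambda_1''$, then
\[
\lambda_1a^2\leq\mu\lambda_1'(a')^2+(1-\mu)\lambda_1''(a'')^2
\]
by the Cauchy--Schwarz inequality. So it suffices to laminate, with normal $e_1$, the minimizers for $(a',b)$ and $(a'',b)$.

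\medskip
\emph{Step 1: $R\leq\Pi$ on each listed cell.}
For an $(i,j)$-translation we have $R\leq\Pi$ at $X_i$ and $X_j$, and $R-\Pi$ is separately convex. This settles the simple cells. It also settles the triangles \eqref{eq:triangle}, since each of their points lies on a vertical segment joining $[X_j,X_i]$ to the line on which $\Pi=W_i$.

On a branch, it suffices to show that $d(t):=\bigl(R(Z(t))-\Pi_t(Z(t))\bigr)_+$ vanishes. We have $d(t_0)=0$, because $Z(t_0)$ lies in the cell $[X_3,X_1]$ of the seed. Let $t'$ be slightly further along the branch than $t$, and put $Y=(c(t'),s(t))$. On both branches $c$ moves towards $a_n$ and $s$ increases. Therefore
\[
Y\in[X_n(t),Z(t)],\qquad Z(t')\in[Y,X_2(t')].
\]
The first inclusion gives $R(Y)-\Pi_t(Y)\leq d(t)$. By \eqref{eq:dotPi}, $\Pi_{t'}(Y)-\Pi_t(Y)=O(|t'-t|^3)$. The second inclusion now gives
\[
d(t')\leq d(t)+O(|t'-t|^3).
\]
This holds uniformly on compact parts of the branch that exclude its final time. Hence $d=0$, by continuity also at the final time. In terms of composites, this is a differential scheme, in which thin layers of the phases $2$ and $n$ are added alternately in orthogonal directions.

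Finally, suppose that the left branch ends with $q=0$ at $T_3<\sigma_2$. Then $\Pi_{T_3}$ is symmetric in $a$ and $b$. So $R\leq\Pi_{T_3}$ at all four corners of the square $[s,c]^2$, and hence on $\Delta_{T_3}$.

\medskip
\emph{Step 2: $Q\geq\Pi$ on each listed cell.}
The listed $(1,3)$-translations lie below $W$, so \eqref{eq:minorant} applies to them. The two branches are covered by Propositions~\ref{prop:left} and~\ref{prop:right}, with $u=t_0$.

Consider next a listed simple or terminal $(2,3)$-translation, with parameter $T\in(t_0,\sigma_2]$. Let $\tilde\varphi$ be the $3$-trajectory with $\tilde\varphi(T)=\varphi_{23}(T)$. By \eqref{eq:steep} and \eqref{eq:flow}, $0<\tilde\varphi<\varphi_{23}$ on $[0,T)$. We claim that
\begin{equation}\label{eq:m1}
m_1\geq0\quad\text{at }(t_0,\tilde\varphi(t_0)).
\end{equation}
In Case A this was noted in Section~\ref{sec:list}. In Case C, let $\varphi$ be the left branch. Then $T\geq T_3$ and $\tilde\varphi(T_3)\leq\varphi_{23}(T_3)=\varphi(T_3)$. So $\tilde\varphi(t_0)\leq\varphi(t_0)$, and \eqref{eq:m1} follows from \eqref{eq:monotone}. Proposition~\ref{prop:left} now gives the desired bound. The remaining parameter $T=0$, in Case A, is covered by \eqref{eq:minorant}.

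Lastly, consider a listed simple $(1,2)$-translation, with parameter $T$. At $(t_0,\varphi_{12}(t_0))$ we have $m_3\geq0$; in Case C this follows from \eqref{eq:monotone}, since the seed has $\varphi>\varphi_{12}$. If $T\geq t_0$, Lemma~\ref{lem:m3} then gives $\Pi\leq W$, and the same holds for the terminal translation in the limit. If $T<t_0$, we are in Case C and $T\geq T_1$. Let $\varphi$ be the right branch, and let $\tilde\varphi$ be the $1$-trajectory with $\tilde\varphi(T)=\varphi_{12}(T)\leq\varphi(T)$. Since $\tilde\varphi$ increases and $\varphi_{12}$ decreases,
\[
\varphi_{12}\leq\tilde\varphi\leq\varphi\quad\text{on }[T,t_0].
\]
Comparing with the seed by means of \eqref{eq:monotone} and \eqref{eq:order}, we find that $m_3\geq0$ and $b_1\geq b_3$ at $(t_0,\tilde\varphi(t_0))$. So Proposition~\ref{prop:right} applies.

\medskip
\emph{Step 3: the remaining points.}
Let $C_l=\{(a,b)\in\cK:Q=W_l\}$. On $C_l$ we have $Q=R=W$. It remains to show that the union $\Omega$ of the listed cells and the sets $C_l$ is all of $\cK$.

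By its definition, $Q$ is concave as a function of $(a^2,b^2)$, while $W_l\geq Q$ is affine in these variables. So each $C_l$ is convex in the coordinates $(a^2,b^2)$. Also $0\in C_3$. Since $\Sigma\geq\sigma_1I$ on $\cG$, the function $W_1-Q\geq0$ is nonincreasing along rays, so $C_1$ is stable under dilations by factors greater than one. By Steps 1 and 2, the endpoints $X_l$ of each listed cell belong to the corresponding $C_l$. Likewise, the side $a+b=a_i+b_i$ of a triangle \eqref{eq:triangle} lies in $C_i$.

We can therefore form paths in $\Omega$ of the two types
\[
0\to X_3\to X_1\to\infty,\qquad 0\to X_3\to X_2\to X_2'\to X_1\to\infty .
\]
The first and last pieces are radial, and lie in $C_3$ and $C_1$. The piece $X_2\to X_2'$ is straight in the coordinates $(a^2,b^2)$, and lies in $C_2$. The other pieces run through the cells of a $(1,3)$-, a $(2,3)$- and a $(1,2)$-translation, respectively.

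Start from the path with $t=0$, which lies on the axis $b=0$, and move the cells continuously through the list. In Case C, we pass from the first type to the second at the seed, by pulling the point $Z$ of the path up to $X_2$ along $[Z,X_2]$. When a terminal cell is reached, we slide the endpoints to the diagonal within the sets $C_l$, and straighten the path inside the cell, which is convex. We obtain a continuous family of paths in $\Omega$ that begins on the axis and ends on the diagonal.

The first and last paths cover $\partial\cK$. Suppose that an interior point $X$ of $\cK$ lay on none of the paths. Then the increment of $\arg(\,\cdot-X)$ along the path, minus the polar angle of its last ray, would be constant through the family. But its values for the first and the last path differ by $2\pi$. Hence $\Omega=\cK$, and Proposition~\ref{prop:envelope} is proved. \qed

\section{Proof of Theorem~\ref{thm:G}}\label{sec:G}

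The implication (ii)$\Rightarrow$(i) is the stability of $\cG$ under lamination and rotation. Assume (i). The first inequality in (iii) holds by the definition of $Q_\gamma$. The second follows in the same way from Keller's identity, which says that $\sigma^*/\det\sigma^*$ is the effective tensor of $1/\sigma$; see \cite[Chapter~3]{Milton}. It remains to prove (iii)$\Rightarrow$(ii).

\medskip
\emph{Step 1: duality in the volume fractions.}
For $a,b\geq0$, put
\[
J(\theta;a,b)=\min_{(\lambda_1',\lambda_2')\in\cL_\theta}\tfrac12\bigl(\lambda_1'a^2+\lambda_2'b^2\bigr).
\]
We claim that
\begin{equation}\label{eq:dual}
J(\theta;a,b)=\sup_{\gamma_1>\gamma_2>\gamma_3}\bigl(Q_\gamma(a,b)-\gamma\cdot\theta\bigr).
\end{equation}
The inequality $\geq$ follows from $Q_\gamma\leq R_\gamma$. For the converse, note that $J$ is convex in $\theta$, since a lamination is dominated by the corresponding arithmetic mean. As $\theta$ is interior to the simplex, there is $\gamma\in\R^3$ with $R_\gamma(a,b)=J(\theta;a,b)+\gamma\cdot\theta$.

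If $i<j$, replacing the phase $j$ by the phase $i$ in an element of $\cL$ does not increase $\lambda_1'$ or $\lambda_2'$, because the lamination formulas are monotone. If we had $\gamma_i<\gamma_j$, this replacement would strictly lower the minimum $R_\gamma(a,b)$, since $\theta_j>0$. Thus $\gamma_1\geq\gamma_2\geq\gamma_3$. Since $Q_\gamma$ and $R_\gamma$ are continuous in $\gamma$, Proposition~\ref{prop:envelope} gives \eqref{eq:dual}.

\medskip
\emph{Step 2: comparison with laminates.}
Let $\lambda=(\lambda_1,\lambda_2)$ satisfy (iii). By \eqref{eq:dual},
\[
\tfrac12(\lambda_1a^2+\lambda_2b^2)\geq J(\theta;a,b)
\]
for $a\geq b\geq0$. Since $\lambda_1\leq\lambda_2$ and $J$ is symmetric, this holds for all $a,b\geq0$. The set $\cL_\theta+[0,\infty)^2$ is closed and convex, so it contains $\lambda$. Thus there is $\lambda^-\in\cL_\theta$ with $\lambda^-\leq\lambda$ componentwise.

The map $(\lambda_1,\lambda_2)\mapsto(1/\lambda_2,1/\lambda_1)$ commutes with both laminations. It therefore carries $\cL_\theta$ onto the corresponding set for the reciprocal conductivities. So the second inequality in (iii) gives $\lambda^+\in\cL_\theta$ with $\lambda^+\geq\lambda$.

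\medskip
\emph{Step 3: filling in.}
Let $\underline\sigma$ and $\overline\sigma$ be the harmonic and arithmetic means of the $\sigma_l$ with weights $\theta_l$. The set $\cL_\theta$ lies in $[\underline\sigma,\overline\sigma]^2$, and hence so does $\lambda$. It also contains the simple laminates $(\underline\sigma,\overline\sigma)$ and $(\overline\sigma,\underline\sigma)$. Thus each of the four closed quadrants with vertex $\lambda$ contains a point of $\cL_\theta$. This remains true in the coordinates $(1/\lambda_1,\lambda_2)$, in which $\cL_\theta$ is compact and convex. Hence no line strictly separates $\lambda$ from $\cL_\theta$ in these coordinates, and $\lambda\in\cL_\theta$. \qed

\section{Proof of Theorem~\ref{thm:iso}}\label{sec:iso}

The set $\cL_\theta+[0,\infty)^2$ is convex and symmetric, so it contains $(\lambda,\lambda)$ exactly when $\lambda\geq J:=J(\theta;1,1)$. By Section~\ref{sec:G}, the isotropic tensors in $G_\theta$ therefore form an interval. Its lower endpoint is $J$, and the reciprocal of its upper endpoint is the same quantity for the reciprocal conductivities. If $\sigma_{\mathrm{HS}}\leq\sigma_2$, then $J=\sigma_{\mathrm{HS}}$ by \eqref{eq:HS} and \cite{Milton81}. It remains to show that $J=\max H$ when $\sigma_{\mathrm{HS}}>\sigma_2$.

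\medskip
\emph{Step 1: the meaning of $H$.}
For $T\in[\sigma_1,\sigma_2]$, let $\varphi^T(u)=\frac12\Phi(u,T)$. This is the $3$-trajectory that vanishes at $T$. By \eqref{eq:steep}, $0<\varphi^T<\varphi_{23}$ on $[0,T)$. The quotient in \eqref{eq:K} is the function $h_1$ of \eqref{eq:third} along this trajectory, and it can be written as
\[
h_1=\frac{\cos^2\varphi^T(u)}{\sigma_1+u}+\frac{\sin^2\varphi^T(u)}{\sigma_1-u}\geq\frac1{2\sigma_1}.
\]
If $T>\sigma_1$, then $h_1\to\infty$ as $u\uparrow\sigma_1$, locally uniformly in $T$. So the infimum $K(T)$ is attained, and $K$ is continuous on $(\sigma_1,\sigma_2]$. If $T=\sigma_1$, then $h_1\to1/(2\sigma_1)$. So $K(\sigma_1)=1/(2\sigma_1)$, which gives $H(\sigma_1)=\sigma_{\mathrm{HS}}$. Since $K$ is upper semicontinuous and is minimal at $\sigma_1$, it is continuous there as well.

Let $T>\sigma_1$, and let $p$, $e$ be the coefficients of the final translation $\Pi_T$ of $\varphi^T$. Then $q=0$, $p^2=\rho^2(\sigma_2+T)(\sigma_3+T)$, and $\gamma_l-e=p^2/(\sigma_l+T)$ for $l=2,3$. By \eqref{eq:third}, $m_1\geq0$ at some time $u<\sigma_1$ of this trajectory if and only if
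\begin{equation}\label{eq:gamma1}
\gamma_1-\gamma_2\geq(\sigma_2-\sigma_1)\rho^2\bigl(1+(\sigma_3-\sigma_1)K(T)\bigr).
\end{equation}
By \eqref{eq:H}, this is equivalent to
\begin{equation}\label{eq:ge}
\gamma\cdot\theta-e\geq\frac{p^2}{H(T)+T},
\end{equation}
and equality holds in \eqref{eq:gamma1} exactly when it holds in \eqref{eq:ge}.

\medskip
\emph{Step 2: the lower bound.}
We have $J\geq H(\sigma_1)$ by \eqref{eq:HS}. Let $T>\sigma_1$ satisfy $H(T)\geq\sigma_2$; note that $H(T)\leq\sigma_3$ by \eqref{eq:H}. Choose $\gamma_2-\gamma_3>0$ so that $p=H(T)+T$, and choose $\gamma_1$ so that equality holds in \eqref{eq:gamma1}. Then
\[
s(T)=\frac p{\sigma_3+T}\leq1\leq\frac p{\sigma_2+T}\leq c(T),
\]
so $(1,1)\in\Delta_T$. Proposition~\ref{prop:left} and \eqref{eq:dual} give
\begin{equation}\label{eq:lower}
J\geq\Pi_T(1,1)-\gamma\cdot\theta=2p-T-\frac{p^2}{H(T)+T}=H(T).
\end{equation}
Since $\max H\geq\sigma_{\mathrm{HS}}>\sigma_2$, we obtain $J\geq\max H$.

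\medskip
\emph{Step 3: the upper bound.}
Fix $\gamma_1>\gamma_2>\gamma_3$, and put $f(\mu)=\mu^{-2}\bigl(Q_\gamma(\mu,\mu)-\gamma\cdot\theta\bigr)$ for $\mu>0$. By \eqref{eq:dual}, it suffices to show that $f\leq\max H$.

By Step 3 of Section~\ref{sec:envelope}, the diagonal is covered by the terminal cells, an initial interval in $C_3$, a final ray in $C_1$ and, in Cases A and C, an interval in $C_2$ joining the two terminal cells. On $C_l$ we have $f=\sigma_l+\mu^{-2}(\gamma_l-\gamma\cdot\theta)$. This is monotone in $\mu$; it is increasing for $l=3$ and decreasing for $l=1$. So it is enough to estimate $f$ on a terminal cell.

Let $\Pi$ be the terminal translation of this cell and $T$ its parameter. We claim that $T\in[\sigma_1,\sigma_2]$ and that \eqref{eq:ge} holds. There are three possibilities.
\begin{itemize}
\item If $\Pi$ is the terminal $(1,2)$- or $(1,3)$-translation, then $T=\sigma_1$ and $\Pi\leq W$. So $\gamma_l-e\geq p^2/(\sigma_l+\sigma_1)$ for every $l$, which gives \eqref{eq:ge}.
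\item If $\Pi$ is the terminal $(2,3)$-translation, then $T=\sigma_2$, and \eqref{eq:ge} follows from \eqref{eq:m1}.
\item If $\Pi$ ends the left branch with $q=0$, then $T>\sigma_1$ by \eqref{eq:gap}. The branch is $\varphi^T$, and $m_1=0$ at the seed. This again gives \eqref{eq:ge}.
\end{itemize}
Consequently, on the cell,
\[
f(\mu)\leq\frac{2p}\mu-T-\frac{p^2}{\mu^2(H(T)+T)}\leq H(T).
\]
This proves Theorem~\ref{thm:iso}. \qed

\section{Laminates of finite rank}\label{sec:rank}

A laminate of finite rank is obtained from the pure phases by finitely many laminations, in arbitrary directions. Under the mean field $I$, its local field takes finitely many values $A_\nu$, in phases $l(\nu)$ and with weights $\mu_\nu>0$. These arise from $I$ by successive splittings along rank-one segments. Since quasiconvex functions are convex along such segments,
\begin{equation}\label{eq:jensen}
\sum_\nu\mu_\nu F(A_\nu)\geq F(I)\qquad\text{for every quasiconvex }F.
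\end{equation}
Also $\frac12\tr\sigma^*+\gamma\cdot\theta=\sum_\nu\mu_\nu W_{l(\nu)}(A_\nu)$.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
By Theorem~\ref{thm:iso}, $\sigma_{\min}=H(T)>\sigma_2$ for some $T\in(\sigma_1,\sigma_2]$. Choose $\gamma$ as in Step 2 of Section~\ref{sec:iso}. Since $T>\sigma_1$, the proof of Proposition~\ref{prop:left} produces a function $B\leq W$ of the form \eqref{eq:B}, on an interval $[u,T]$ with $u<T$. By \eqref{eq:jensen} and \eqref{eq:lower},
\[
\tfrac12\tr\sigma^*+\gamma\cdot\theta=\sum_\nu\mu_\nu W_{l(\nu)}(A_\nu)\geq\sum_\nu\mu_\nu B(A_\nu)\geq B(I)=\sigma_{\min}+\gamma\cdot\theta .
\]
Suppose that equality holds throughout. Then $W_1(A_\nu)=B(A_\nu)$ whenever $l(\nu)=1$. By \eqref{eq:strict}, these matrices lie outside $D_t$ for every $t\in(u,T)$. Moreover, by \eqref{eq:Bsplit} and continuity in $t$, equality holds in \eqref{eq:jensen} for $F=U_{\kappa(t),r(t)}+2r(t)|w|$ and every $t\in(u,T)$.

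This function $F$ equals $-cs+(c+s)\Re z-\det A$ on $D_t$, and $(c-s)|w|$ outside $D_t$. Also $I\in D_t$. Since the sets $D_t$ are nested, there is an open interval of $t$ on which $\{\nu:A_\nu\in D_t\}$ is constant. On that interval, equality in \eqref{eq:jensen} reads
\begin{equation}\label{eq:hyperbola}
\alpha_0\,c(t)s(t)+\alpha_1c(t)+\alpha_2s(t)+\alpha_3=0
\end{equation}
with constant coefficients. Here $\alpha_0\geq\theta_1>0$ is the total weight outside $D_t$.

We show that \eqref{eq:hyperbola} is impossible. By \eqref{eq:X} and \eqref{eq:param}, $c$ and $s$ are linear forms in $(\cos\varphi,\sin\varphi)$, whose coefficients are rational in $t$ and $\sqrt{P_\pm}$. Continue \eqref{eq:hyperbola} analytically in $t$, along a loop that encloses $\sigma_2$ and $\sigma_3$ but neither $-\sigma_2$ nor $-\sigma_3$. The roots $\sqrt{P_\pm}$ return to their initial values. By \eqref{eq:flow}, $\varphi$ changes by the nonzero imaginary number
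\[
\pm i\,(\sigma_3-\sigma_2)\int_{\sigma_2}^{\sigma_3}|P_+P_-|^{-1/2}\,dt .
\]
Repeating the loop, we see that for fixed $t$, the left-hand side of \eqref{eq:hyperbola} is a Laurent polynomial in $e^{i\varphi}$ with infinitely many zeros. So it vanishes identically. But $c$ and $s$ are nonzero real linear forms in $(\cos\varphi,\sin\varphi)$, so each has a nonzero coefficient of $e^{i\varphi}$. Hence the coefficient of $e^{2i\varphi}$ in \eqref{eq:hyperbola} is nonzero. This contradiction proves the theorem.
\end{proof}

\end{document}
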